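# Spaces of tight contact structures and rational functions

Claude

*Autonomous unpublished manuscript*

The aim of this article is to determine the homotopy type of spaces of tight contact structures whose connected components were classified by E. Giroux [Gi2] and K. Honda [Ho1]. On a solid torus with any convex boundary, the space is equivalent to a finite complex, and a component is contractible exactly when it is universally tight. For integral boundary slopes, and for thickened tori formed by one continued fraction block, we identify the components with spaces of pairs of coprime polynomials. This gives the homotopy type of every space of Legendrian unknots in $\mathbf S^3$. For closed lens spaces we obtain results on contact mapping class groups only; the full homotopy type remains a conjecture.

The closest earlier work concerns universally tight structures. Y. Eliashberg and N. Mishachev [EM] proved that the tight structures on the ball form a contractible space. E. Fernández, J. Martínez-Aguinaga and F. Presas [FMP] extended this to a class of universally tight handlebodies, and treated the Legendrian unknots stabilized with one sign only. Fernández and H. Min [FM] treated Legendrian Seifert fibrations with boundary, and Min [Mi] computed the contact mapping class groups of the universally tight lens spaces. Our main concern is the virtually overtwisted case.

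Part 1 states the results. Part 2 cuts families of contact structures along meridian discs and arrives at a finite poset. Part 3 shows that the same poset describes a space of planar vector fields with only saddles. Part 4 completes the proofs.

## 1 Presentation of the results

Contact structures are positive and cooriented. Contactomorphisms preserve the coorientation, and diffeomorphisms fix a collar of the boundary. The sign $\simeq$ and the words "equivalent" and "contractible" refer to weak homotopy equivalence.

Let $\mathcal R_{a,b}$ be the space of pairs $(f,g)$ of coprime monic complex polynomials of degrees $a$ and $b$, and put $k=\min(a,b)$. Euclidean division gives $\mathcal R_{a,b}\cong\mathbf C^{|a-b|}\times\mathrm{Rat}_k$, where $\mathrm{Rat}_k=\mathcal R_{k,k}$ is the space of based rational maps of degree $k$. For $k\ge1$, the resultant induces an isomorphism $\pi_1(\mathcal R_{a,b})\cong\mathbf Z$, and $\pi_i(\mathrm{Rat}_k)\cong\pi_{i+2}(\mathbf S^2)$ for $1\le i<k$ [Se]. The homology of $\mathrm{Rat}_k$ is that of the braid group on $2k$ strands [CCMM].

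### A The solid torus

Let $V=\mathbf D^2\times\mathbf S^1$, with coordinates $(z=re^{i\varphi},\theta)$. Given integers $n\ge1$ and $q$, let $\mathcal X_{n,q}$ be the space of tight structures on $V$ defined on a fixed collar by
$$\sin\psi\,dr-\cos\psi\,d\theta=0,\qquad \psi=n\varphi+q\theta .$$
The boundary is convex, with $2\gcd(n,q)$ dividing curves $\{\sin\psi=0\}$. The homotopy type depends only on this dividing set, by the argument of [Gi2, lemme 3.13]. So these spaces cover all tight solid tori with convex boundary. When $\gcd(n,q)=1$, their components are given by [Gi2, théorème 1.6].

**Theorem 1.1.** *The space $\mathcal X_{n,q}$ is equivalent to a finite complex $K_{n,q}$ whose vertices are diagrams of $n$ chords. Its universally tight components are contractible. Every other component has Euler characteristic zero, and hence is not contractible.*

The case $q=1$ is that of the integral slope $-n$ in the convention of [Ho1].

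**Theorem 1.2.** *For every $n\ge1$,*
$$\mathcal X_{n,1}\simeq\coprod_{a+b=n-1}\mathcal R_{a,b}.$$
*On the component $\mathcal R_{a,b}$, the relative Euler number of a meridian disc is $b-a$.*

Since $\mathrm{Diff}(V)$ is contractible [Ha1, Ha2], the corresponding contactomorphism group is equivalent to $\Omega\,\mathrm{Rat}_k$. Its group of components is $\mathbf Z$ for $k\ge1$, and its identity component is not contractible for $k\ge2$. Every group $\pi_i(\mathbf S^2)$, $i\ge3$, occurs among the homotopy groups of these contactomorphism groups.

### B The thickened torus

Prescribe on each boundary component of $\mathbf T^2\times[0,1]$ a convex germ with two dividing curves. Assume that the set $B$ of lattice points defined in [Gi2, 1.C] consists of $m+1\ge2$ collinear points. Let $\mathcal Y_m$ be the space of tight structures with these germs which are *minimally twisting*: the slope of every convex torus parallel to the boundary lies between the two boundary slopes.

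**Theorem 1.3.** *One has*
$$\mathcal Y_m\simeq\coprod_{a+b=m}\{(f,g)\in\mathcal R_{a,b}\mid f(0)g(0)=1\}.$$

For $a=b=1$ the component is $\mathbf C\setminus\{0,1,-1\}$. As $\mathrm{Diff}(\mathbf T^2\times[0,1])$ has contractible components [Ha1, Ha2], the smoothly trivial contact mapping classes then form a free group of rank three.

### C Legendrian unknots

Let $\mathcal L_{a,b}$ be the space of unknotted Legendrian embeddings of $\mathbf S^1$ in the standard $\mathbf S^3$ with $\mathrm{tb}=-1-a-b$ and $\mathrm{rot}=a-b$. These spaces, for $a,b\ge0$, are the components of the space of Legendrian unknots [EF].

**Theorem 1.4.** *For all $a,b\ge0$, one has $\mathcal L_{a,b}\simeq \mathrm U(2)\times\mathrm{Rat}_{\min(a,b)}$.*

The case $ab=0$ is due to [FMP].

### D Lens spaces

For $a+b=p-2$, let $\xi_{a,b}$ be the structure on $\mathbf L_{p,1}$ given by Legendrian surgery on a knot of $\mathcal L_{a,b}$. These are all the tight structures on $\mathbf L_{p,1}$, and $\xi_{a,b}$ is virtually overtwisted when $ab>0$ [Gi2, théorème 1.1 and 1.E].

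**Theorem 1.5.** *Let $\xi$ be a tight structure on a lens space $L$, and let $G$ be the kernel of $\pi_0\mathrm{Cont}(L,\xi)\to\pi_0\mathrm{Diff}(L)$.*

**a)** *The group $G$ is finitely generated.*

**b)** *For $\xi=\xi_{a,b}$ with $ab>0$, it is cyclic, of order dividing $\gcd(a,b)$.*

The explicit forms of 3.B suggest the following statement, which we have not proved.

**Conjecture 1.6.** For $ab>0$, the component of $\xi_{a,b}$ in the space of contact structures on $\mathbf L_{p,1}$ is equivalent to the space of pairs of binary forms of degrees $a,b$ with nonzero resultant, modulo $(f,g)\sim(\lambda f,\lambda^{-1}g)$.

### E Two topological tools

A finite poset carries the topology whose open sets are the down-sets. It is then equivalent to its nerve [Mc].

**Lemma 1.7** [Mc, Theorem 6]. *A map $\pi$ from a space to a finite poset $Q$ is an equivalence if every $\pi^{-1}(Q_{\le x})$ is open and contractible.*

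**Lemma 1.8.** *Let $Z$ be a metrizable space and $(U_p)$ a family of open subsets indexed by a poset $P$. Assume that for every $z$ the poset $\{p\mid z\in U_p\}$ has contractible nerve.*

**a)** *The space $Z$ is equivalent to the realization of the semi-simplicial space with $k$-simplices $\coprod_{p_0<\dots<p_k}U_{p_0}\cap\dots\cap U_{p_k}$.*

**b)** *Given a map from a finite polyhedron to $Z$, there are a triangulation and an order-preserving map $\sigma\mapsto p_\sigma$ from its simplices to $P$ such that each closed simplex $\sigma$ is sent into $U_{p_\sigma}$.*

*Proof.* The projection from the realization to $Z$ is a Serre microfibration [GRW, Proposition 2.8] with contractible fibres. It is therefore a Serre fibration [We, Lemma 2.2], which gives a).

For b), lift the given map to the realization. Finitely many barycentric coordinates $t_p$ occur, say $N$. Triangulate so finely that $t_p>0$ on every simplex meeting $\{t_p\ge1/N\}$. The indices $p$ for which this set meets $\sigma$ form a nonempty chain. Let $p_\sigma$ be its largest element. □

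Microfibrations were introduced into convex surface theory in [FMP]. The use of systems of parallel surfaces goes back to [Ha1].

## 2 Tomography of the solid torus

### A Uniqueness lemma

A *diagram* is an isotopy class of $n$ disjoint chords joining $2n$ marked points, numbered counterclockwise, on the boundary of a disc. The complementary regions are alternately positive and negative.

A *meridian disc* is the graph of a function $\mathbf D^2\to(-\pi,\pi)$ which is constant near the boundary. For a given $\xi\in\mathcal X_{n,q}$, the convex meridian discs are dense [Gi1, Ho1]. The dividing set of such a disc is a diagram. Its endpoints are the points $\cos\psi=0$, which we label by the value of $\psi$ modulo $2n\pi$. The positive boundary arcs are those where $\cos\psi<0$.

Two disjoint convex meridian discs, with diagrams $\Gamma$ below and $\Gamma'$ above, bound a ball. After rounding the edges, the dividing set of its boundary is obtained by joining the point $i$ of $\Gamma$ to the point $i+1$ of $\Gamma'$. We call $(\Gamma,\Gamma')$ a *layer* if this curve is connected.

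A chain $(\Gamma_0,\dots,\Gamma_k)$ of diagrams is *tight* if it appears on successive convex discs of a tight cylinder $\mathbf D^2\times I$ with the above collar. This does not depend on $q$, as one sees by using the coordinate $\varphi+q\theta/n$. The tight pairs are the layers.

**Lemma 2.1.** *Fix finitely many disjoint meridian discs in $V$ and a diagram on each. Consider the contact structures, standard on the collar, for which the discs are convex with these diagrams and the complementary balls are tight. They form an empty or contractible space, and either all of them are tight or none is. The same holds in a cylinder.*

*Proof.* The representatives of a diagram form a contractible space. So do the multicurves dividing a given foliation, and the foliations divided by a given multicurve. By Giroux's realization lemma with parameters ([Gi2, 2.B–C], [GM]), the space is thus equivalent to the subspace where the germs along the discs are prescribed.

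This subspace is a product of spaces of tight structures on balls with a prescribed convex boundary germ. Each factor is empty if the dividing set is disconnected, and contractible otherwise [EM]. The last assertion follows from Gray's theorem. □

A tight chain stays tight when terms are deleted or repeated. Lemma 2.1 also gives the *substitution rule*: if $(\dots,\Gamma,\Gamma',\dots)$ and $(\Gamma,\Delta_1,\dots,\Delta_j,\Gamma')$ are tight, then so is $(\dots,\Gamma,\Delta_1,\dots,\Delta_j,\Gamma',\dots)$.

### B Bypass lemma

A *bypass move* takes place in a subdisc which meets the diagram in three parallel arcs. It rotates this pattern counterclockwise by a third of a turn. The following facts belong to the theory of the contact category of the disc [Ho2, Ma, HT].

**Lemma 2.2. a)** *A chain is tight if and only if, after inserting terms, it becomes a chain $(\Delta_0,\dots,\Delta_m)$ in which each term equals the preceding one or comes from it by a bypass move, and each $(\Delta_0,\Delta_j)$ is a layer.*

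**b)** *If $(\Gamma,\Delta,\Gamma)$ is tight, then $\Delta=\Gamma$.*

*Proof.* **a)** Every contact structure on the cylinder is a stack of bypass attachments [Ho2], so the condition is necessary. Conversely, under this condition each attachment keeps the dividing set of the boundary sphere connected. It is therefore a trivial bypass on that sphere, and it preserves tightness [Ho2].

**b)** By a), we may assume that $\Delta\ne\Gamma$ comes from $\Gamma$ by one move. This move involves three distinct chords, since otherwise it would be trivial or create a closed curve. Deleting an outermost chord common to two diagrams does not change the number of curves obtained by joining them. We may therefore assume $n=3$. In that case $(\Delta,\Gamma)$ is not a layer, a contradiction. □

### C The poset of layers

Write $(\Gamma_0',\Gamma_1')\le(\Gamma_0,\Gamma_1)$ when $(\Gamma_0,\Gamma_0',\Gamma_1',\Gamma_1)$ is tight. By substitution and Lemma 2.2-b), this makes the set of layers a finite poset $\mathcal Q_n$.

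Let $\mathcal Q_{n,q}$ be the set of layers realized by two convex meridian discs in some $\xi\in\mathcal X_{n,q}$. By Lemma 2.1, it is a down-set, and the position of the two discs is irrelevant.

Let $P$ be the set of pairs of meridian discs, one strictly below and one strictly above $\{\theta=0\}$, ordered by strict nesting. For $\xi\in\mathcal X_{n,q}$, the pairs of convex discs form a downward directed subset of $P$. Their layers depend monotonically on them, so there is a least such layer, which we denote by $\ell(\xi)$.

**Proposition 2.3.** *The map $\ell\colon\mathcal X_{n,q}\to\mathcal Q_{n,q}$ is an equivalence.*

*Proof.* Fix $\lambda\in\mathcal Q_{n,q}$. For $p\in P$, let $U_p$ be the open set of structures for which both discs of $p$ are convex and have layer at most $\lambda$. These sets cover $Z=\{\ell\le\lambda\}$, and Lemma 1.8 applies because the relevant posets are downward directed.

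By Lemma 2.1, for $p_0<\dots<p_k$ the intersection of the $U_{p_i}$ has one contractible component for each sequence $\lambda_0\le\dots\le\lambda_k\le\lambda$. Hence $Z$ is equivalent to the nerve of $P\times\mathcal Q_{\le\lambda}$, where $(p,\mu)<(p',\mu')$ means $p<p'$ and $\mu\le\mu'$. This poset is upward directed, so $Z$ is contractible. Apply Lemma 1.7. □

## 3 Saddle fields

### A Breaking lemma

A *polygon* is a closed disc $\Pi\subset\mathbf C$ with $2n$ convex corners and smooth sides, which are alternately called *entrances* and *exits*. A *saddle field* on $\Pi$ is a vector field
$$v=\overline{e^{h}fg}$$
pointing strictly inwards along the closed entrances and strictly outwards along the closed exits. Here $h$ is a smooth complex function and $(f,g)$, which is part of the data, is a pair of coprime monic polynomials with roots in $\operatorname{Int}\Pi$. The roots of $f$ are the *positive* zeros and those of $g$ the *negative* zeros. A zero of order $j$ is a saddle of index $-j$, with $j+1$ incoming and $j+1$ outgoing separatrices.

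Let $\mathcal S(\Pi)$ be the space of saddle fields. The Poincaré–Hopf formula gives $\deg fg=n-1$. For given $(f,g)$, the boundary condition confines $\operatorname{Im}h$ to an interval at each boundary point. So, up to a constant in $2\pi i\mathbf Z$, the possible functions $h$ form a nonempty convex set, and
$$\mathcal S(\Pi)\simeq\coprod_{a+b=n-1}\mathcal R_{a,b}.\tag{1}$$

All indices are negative, so $v$ has no closed orbit and no closed transversal. Hence a trajectory meets a transverse arc at most once. By the Poincaré–Bendixson theorem, every half-trajectory reaches the boundary or tends to a zero. A *connection* is a trajectory joining two zeros.

A diagram with endpoints at the corners *divides* $v$ if it has a representative with the following properties:

- $v$ crosses it transversally, from the positive regions to the negative ones;
- the entrances and the positive zeros lie in positive regions, and the exits and the negative zeros in negative ones.

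This is an open condition on $v$. We also allow positive regions to contain end segments of the exits, since pushing these segments inwards gives transverse arcs which end at the corners.

Suppose that $v$ has no connection. The union of the entrances and the closed incoming separatrices of the positive zeros then has a thin neighbourhood whose frontier is transverse to $v$. This frontier has no closed component, so it is a diagram $\Gamma(v)$ dividing $v$. It is determined by which entrances these separatrices link together.

For saddle fields $v,v'$ with the same $(f,g)$, let $\angle(v,v')=\operatorname{Im}(h'-h)$, normalized to lie in $(-\pi,\pi)$ on $\partial\Pi$. This is the *clockwise* angle from $v$ to $v'$. We write $v_0\le\dots\le v_k$ if all $\angle(v_j,v_{j+1})\ge0$ and $\angle(v_0,v_k)<\pi$.

**Lemma 3.1.** *Every $v$ is approximated by fields $v_-\le v\le v_+$ without connections, which agree with $v$ outside small neighbourhoods of one point on each connection.*

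*Proof.* Take a small flow box around a point of a connection, meeting no other separatrix. All other trajectories through the box run from an entrance to an exit. Rotate the field slightly inside the box, in either direction. The two halves of the connection now follow such trajectories, and no other separatrix changes. Repeat this for each connection, always in the same direction. □

### B Monotonicity lemma

Let $Y=\mathbf L_{n+1,1}$ be the unit circle bundle of $\mathcal O(-n-1)\to\mathbf{CP}^1$ for the Fubini–Study metric. Its connection form $\vartheta$ has the complex tangencies as kernel, and $\vartheta\wedge d\vartheta>0$. Let $w=|w|e^{i\theta}$ be the fibre coordinate over $\mathbf C$.

For $(f,g)\in\mathcal R_{a,b}$ with $a+b=n-1$, the product $fg$ defines a bundle map $\mathcal O(-n-1)\to T^*\mathbf{CP}^1$, invertible away from its roots. So $\Lambda=\operatorname{Im}(w\,fg\,dz)$ is a global form. Its restriction $\beta$ to $Y$ satisfies $\beta\wedge d\beta\ge0$, with equality only over the roots. Put
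$$\alpha=\beta+u\,\vartheta .\tag{2}$$
Here $u$ is a function on $\mathbf{CP}^1$ which is locally constant near the roots, positive at those of $f$, negative at those of $g$, and so small that $|\beta\wedge du\wedge\vartheta|\le\frac12\beta\wedge d\beta$. Such functions form a nonempty convex set, stable under multiplication by $\varepsilon\in(0,1]$.

**Lemma 3.2.** *The form $\alpha$ defines a tight contact structure on $Y$.*

*Proof.* The form $\beta\wedge d\vartheta$ vanishes because both factors are horizontal. The form $\vartheta\wedge d\beta$ vanishes because $d\Lambda$ is zero on complex lines. Hence
$$\alpha\wedge d\alpha=\beta\wedge d\beta+\beta\wedge du\wedge\vartheta+u^2\,\vartheta\wedge d\vartheta>0 .$$

To prove tightness we may, by Gray's theorem, take $u$ with compact support in $\mathbf C$ and replace it by $\varepsilon u$ with $\varepsilon$ small. On the disc bundle put
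$$\eta=dd^c\big(u\,(\|w\|^2+|z|^2)\big),\qquad \Omega=d\Lambda+\varepsilon\eta .$$
The form $\eta$ has type $(1,1)$, so $\Omega^2=(d\Lambda)^2+\varepsilon^2\eta^2$. Near the fibres over the roots, $u\eta$ is Kähler and its restriction to $Y$ is horizontal. There $\Omega^2>0$ and $\alpha\wedge\Omega=\beta\wedge d\beta+\varepsilon^2\vartheta\wedge u\eta>0$. Elsewhere both inequalities hold for small $\varepsilon$. The structure is thus weakly fillable, hence tight [Gr, El]. □

We now transfer these structures to $V$. Assume $\Pi\subset\{|z|<1/2\}$. Prolong the corners by disjoint arcs to the rays $\cos n\varphi=0$, so that the entrances face the sectors $\cos n\varphi<0$. Every saddle field extends to $\mathbf D^2$ without new zeros, transversally to these arcs, so as to equal $\bar z^{\,n-1}$ for $|z|\ge1/2$. This is clear for a regular polygon, and the general case is diffeomorphic to that one. The constraints on $h$ are convex, so the extension can be chosen continuously in $v$, or so as to preserve a given increasing sequence.

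Take $u$ with support in $\Pi$ and pull back (2) by $(z,\theta)\mapsto(z,\theta+\operatorname{Im}h)$. For $r\ge1/2$ the resulting structure has the equation
$$\sin\psi\,dr+\cos\psi\,(\mu\,d\varphi-\nu\,d\theta)=0,\qquad\psi=n\varphi+\theta,$$
with $(\mu,\nu)=(r,0)$. For general functions $\mu,\nu$ of $r$, the contact condition reads
$$\mu+n\nu+(\mu\nu'-\mu'\nu)\cos^2\psi>0 .$$
So we can let $(\mu,\nu)$ turn monotonically through the first quadrant until it equals $(0,1)$. All the tori $r=\mathrm{const}$ involved are convex with the same dividing set, so tightness is preserved [Gi2, lemme 2.6]. We obtain a map
$$\Xi\colon\mathcal S(\Pi)\to\mathcal X_{n,1},$$
well defined up to homotopy.

**Lemma 3.3.** *If $v_0\le\dots\le v_k$ are divided by $\Gamma_0,\dots,\Gamma_k$, then this chain is tight and $(\Gamma_0,\Gamma_k)\in\mathcal Q_{n,1}$.*

*Proof.* Extend the fields as above, and rotate them slightly to make the inequalities strict. Let $v$ be any field between $v_0$ and $v_k$. In $\Xi(v)$, the graphs of the functions $\angle(v,v_j)$ are successive disjoint meridian discs.

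Over $\Pi$, and for small $u$, the characteristic foliation of the $j$-th graph is directed by a field close to $v_j$. Its singularities lie near the zeros and have the sign of $\alpha(\partial_\theta)=u$. The singularities in the outer collar have the sign of $-\cos\psi$. Thus the foliation is transverse to the prolonged $\Gamma_j$, and every singularity lies in a region of its own sign.

These properties survive a small generic perturbation, which makes the disc convex. There is no closed leaf, by tightness. The stable manifolds of the positive singularities lie in the positive regions, and the unstable manifolds of the negative ones lie in the negative regions. Every other leaf crosses $\Gamma_j$ exactly once. Hence $\Gamma_j$ is the dividing set [Gi1]. □

By Lemma 2.2-b), a field is therefore divided by at most one diagram. Call a pair of divided fields $v_-\le v\le v_+$ a *bracket* of $v$. Its diagrams form a layer. Any bracket can be made strict by a small rotation, and it then encloses every bracket sufficiently close to $v$. By Lemmas 3.1 and 3.3, there is a least layer $\ell(v)\in\mathcal Q_{n,1}$ among those of the brackets, and it is the layer of every bracket close enough to $v$.

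For $\lambda\in\mathcal Q_n$, the set $\mathcal S_\lambda(\Pi)=\{v\mid\ell(v)\le\lambda\}$ is open, since the rotations producing a bracket of $v$ can be applied to nearby fields.

**Proposition 3.43.** *Every $\mathcal S_\lambda(\Pi)$ is contractible.*

The proof is by induction on $n$ and occupies the rest of this part. For $n=1$ there is one layer and no zero, so the statement follows from (1).

### C Reduction lemma

Let $n\ge2$ and $\lambda=(\Gamma_0,\Gamma_1)$. An outermost chord of $\Gamma_0$ isolates a side $X$. Replacing $v$ by $-v$ and exchanging all signs if necessary, we assume that $X$ is an exit. Let $E',X,E,X'$ be consecutive sides in counterclockwise order.

Given a diagram $\Delta$ which does not isolate $E$, let $\rho\Delta$ be obtained by joining the two endpoints of $E$. It has $n-1$ chords and lives on a polygon in which $X,E,X'$ are fused into one exit. In the other direction, $\iota$ inserts a chord isolating $X$, so that $E$ lies in the region of $E'$. Thus $\rho\iota$ is the identity and $\iota\rho\Gamma_0=\Gamma_0$.

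**Lemma 3.5. a)** *If $(\Gamma_0,\Delta_1,\dots,\Delta_k)$ is tight, then no $\Delta_j$ isolates $E$, and the chains $(\rho\Gamma_0,\rho\Delta_1,\dots,\rho\Delta_k)$ and $(\Gamma_0,\iota\rho\Delta_1,\Delta_1)$ are tight.*

**b)** *If $(\rho\Gamma_0,\Delta'_1,\dots,\Delta'_k)$ is tight, so is $(\Gamma_0,\iota\Delta'_1,\dots,\iota\Delta'_k)$.*

*Proof.* When $\Gamma_0$ is joined to $\Delta$, the chord isolating $X$ connects the two endpoints of $E$ in $\Delta$. Hence $(\Gamma_0,\Delta)$ is a layer if and only if $\Delta$ does not isolate $E$ and $(\rho\Gamma_0,\rho\Delta)$ is a layer. The operations $\rho$ and $\iota$ take place at the boundary, so they commute with bypass moves. Finally, $\Delta$ comes from $\iota\rho\Delta$ by a bypass move in a neighbourhood of $X\cup E$. All the assertions now follow from Lemma 2.2-a). □

### D Tether lemma

A *tether* is a trajectory from $E$ to a positive zero. The next argument is a version for vector fields of the pinwheel obstruction of [HKM].

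**Lemma 3.6. a)** *Every $v\in\mathcal S_\lambda(\Pi)$ has a tether.*

**b)** *Distinct tethers end at distinct zeros.*

**c)** *Any neighbourhood of the closure of a tether of $v$ contains the closure of a tether of each field close enough to $v$.*

*Proof.* **a)** We first show that the trajectories on the two sides of a connection cannot both come from $E$. If they did, two of them would bound a disc together with a segment of $E$ and a short transversal across the connection. The total index in this disc would be $0$ or $1$, according as the field leaves or enters along the transversal. But the disc contains one end of the connection, so its total index is negative.

Now suppose that $v$ has no tether. Break the connections one at a time as in Lemma 3.1. Each time, choose the direction of rotation so that the incoming separatrix of the terminal zero follows a side which does not come from $E$. This gives a field $v'\in\mathcal S_\lambda(\Pi)$ with no connection and no tether. Then $\Gamma(v')$ isolates $E$ while $(\Gamma_0,\Gamma(v'))$ is tight, contradicting Lemma 3.5.

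**b)** Two tethers with the same end would bound, with a segment of $E$, a region which no trajectory can leave. This is impossible, since only finitely many trajectories tend to a zero.

**c)** Take a small polygon $O$ around the terminal zero on which $v$ is a saddle field. Take a short arc $J\subset E$ around the origin of the tether. The trajectories from $J$ enter $O$, and those from the two ends of $J$ leave $O$ through different exits. This remains true for nearby fields. By connectedness, some trajectory from $J$ never leaves $O$. It tends to a zero in $O$, which is positive. □

### E Splitting lemma

Let $T$ be an arc from $\operatorname{Int}X$ to $\operatorname{Int}X'$ running near $E$, tangent to these sides at its ends. It cuts $\Pi$ into a region $\Pi''$ containing $E$ and a polygon $\Pi'$ with $2n-2$ sides, one exit of which contains $T$.

Call $v$ *split* if it restricts to a saddle field on $\Pi'$ and the one remaining zero $x\in\Pi''$ is positive. One incoming separatrix of $x$ then comes from $E$, and the other crosses $T$.

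**Lemma 3.7.** *Every map from a sphere to $\mathcal S_\lambda(\Pi)$ is homotopic in $\mathcal S_\lambda(\Pi)$ to a family of split fields, for a suitable $T$.*

*Proof.* A *pocket* is a closed disc $A\supset E$ cut off from $\Pi$ by an arc from $\operatorname{Int}X$ to $\operatorname{Int}X'$. Call it *admissible* for $v$ if:

1. its frontier contains no zero, and its interior relative to $\Pi$ contains the closure of a tether;
2. some bracket of $v$ with layer at most $\lambda$ is divided by curves whose positive regions contain a neighbourhood of $A$.

Admissibility is open in $v$, by Lemma 3.6-c).

*The admissible pockets of $v$, ordered by inclusion, have contractible nerve.* For each of the finitely many tethers, consider the admissible pockets containing its closure in their interior. Every chain lies in one of these subposets, and there is at least one tether. By the nerve theorem, it suffices to show that each intersection of these subposets is nonempty and downward directed.

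The union of $E$ and any set of closed tethers is a tree, by Lemma 3.6-b). It therefore has a basis of neighbourhoods which are pockets. The small ones satisfy condition 2. Indeed, the fields $v_\pm$ of Lemma 3.1 agree with $v$ near the tree, so their positive regions contain a neighbourhood of it. This proves the claim.

*Changes inside an admissible pocket stay in $\mathcal S_\lambda(\Pi)$.* Call a saddle field $v'$ a *modification of $v$ in $A$* if it agrees with $v$ outside $A$, signs included, and has only positive zeros in $A$. Take the two rotations giving the bracket of condition 2. Cut them off so that they vanish on $A$ and are unchanged near the dividing curves. Applied to $v'$, they give a bracket with the same diagrams.

*Construction of the homotopy.* Lemma 1.8-b) gives a triangulation of the sphere and pockets $A_\sigma$, admissible over $\sigma$ and increasing with $\sigma$. Choose $T$ so that $\Pi''$ lies in the relative interior of all of them. Over $\sigma$, the pocket $A_\sigma$ contains a constant number $j\ge1$ of zeros, counted with multiplicity.

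The zeros of a modification in $A_\sigma$ range over $\operatorname{Sym}^j(\operatorname{Int}A_\sigma)$. Those of a split modification range over $\operatorname{Int}\Pi''\times\operatorname{Sym}^{j-1}(\operatorname{Int}A_\sigma\setminus\Pi'')$. Both spaces are contractible. Once the zeros are chosen, the winding numbers agree with the boundary conditions, and $h$ ranges over a nonempty convex set in either case.

We can therefore proceed by induction on the simplices. Over $\sigma\times\{1\}$ we extend by split modifications in $A_\sigma$, and then over $\sigma\times[0,1]$ by modifications in $A_\sigma$. □

### F End of the induction

*Proof of Proposition 3.43.* Let $v_\kappa$, $\kappa\in\mathbf S^d$, be a family in $\mathcal S_\lambda(\Pi)$. We allow $d=-1$, which proves nonemptiness. By Lemma 3.7, we may assume that the fields are split.

If a split field $v$ has no connection, the description of $\Gamma(v)$ by separatrices gives
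$$\Gamma(v|_{\Pi'})=\rho\,\Gamma(v).\tag{3}$$
If moreover the separatrix which reaches $x$ through $T$ comes from $E'$, then
$$\Gamma(v)=\iota\,\Gamma(v|_{\Pi'}).\tag{4}$$

By (3) and Lemma 3.5-a), the fields $v_\kappa|_{\Pi'}$ lie in $\mathcal S_{\lambda'}(\Pi')$, where $\lambda'=(\rho\Gamma_0,\rho\Gamma_1)$. By induction, this family extends over the ball $\mathbf B^{d+1}$ inside $\mathcal S_{\lambda'}(\Pi')$. The split extensions of a field on $\Pi'$ form a contractible space. So $v_\kappa$ extends to a family of split fields indexed by the ball, with restrictions in $\mathcal S_{\lambda'}(\Pi')$. We shall bring this family into $\mathcal S_\lambda(\Pi)$ by a shear.

Take a thin collar in $\Pi'$ of the exit containing $T$. Give it positively oriented coordinates $(s,t)\in[0,1]^2$ such that the exit is $\{s=1\}$, the edge $\{t=0\}$ lies in $E'$, and $ds(v_\kappa)>0$ for all $\kappa$. Let $\chi$ be a smooth function, positive in the open square and zero elsewhere. For $c\ge0$ put
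$$v^c=v+c\,\chi\,ds(v)\,\partial_t .$$

This turns the field counterclockwise, so $v^c\le v$. It preserves the order between fields, since it adds the same function to their slopes. It does not affect the incoming separatrices of the zeros in $\Pi'$.

For large $c$, uniformly on compact families, the separatrix of $v^c$ which reaches $x$ through $T$ comes from $E'$. Indeed, followed backwards, it is driven arbitrarily close to $t=0$ while $s>1/2$. There $dt(v)$ is bounded below by a positive constant, so it meets $E'$.

*For $\kappa\in\mathbf S^d$ and all $c\ge0$, the field $v_\kappa^c$ lies in $\mathcal S_\lambda(\Pi)$.* Take a close bracket $v_\pm$ of $v_\kappa$ without connections. Its diagrams $\Gamma_\pm$ make $(\Gamma_0,\Gamma_-,\Gamma_+,\Gamma_1)$ tight. For large $C\ge c$, we have $(v_-)^C\le v_\kappa^c\le v_+$, and $(v_-)^C$ has diagram $\iota\rho\Gamma_-$ by (3) and (4). The chain $(\Gamma_0,\iota\rho\Gamma_-,\Gamma_+,\Gamma_1)$ is tight by Lemma 3.5-a) and substitution.

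*For large $c$ and all $\kappa\in\mathbf B^{d+1}$, the field $v_\kappa^c$ lies in $\mathcal S_\lambda(\Pi)$.* Take again a close bracket $v_\pm$ of $v_\kappa$ without connections, and put $\Gamma'_\pm=\Gamma(v_\pm|_{\Pi'})$. Then $(\rho\Gamma_0,\Gamma'_-,\Gamma'_+,\rho\Gamma_1)$ is tight. The fields $(v_\pm)^c$ form a bracket of $v_\kappa^c$, with diagrams $\iota\Gamma'_\pm$ by (4). By Lemma 3.5, the chains $(\Gamma_0,\iota\Gamma'_-,\iota\Gamma'_+,\iota\rho\Gamma_1)$ and $(\Gamma_0,\iota\rho\Gamma_1,\Gamma_1)$ are tight. Substitution gives the claim.

Together, these two assertions contract the given sphere in $\mathcal S_\lambda(\Pi)$. □

## 4 Proofs of the theorems

### A The solid torus

*Proof of Theorem 1.1.* Let $K_{n,q}$ have one $k$-simplex for each tight chain of distinct diagrams $(\Gamma_0,\dots,\Gamma_k)$ with $(\Gamma_0,\Gamma_k)\in\mathcal Q_{n,q}$. Its faces are the subchains. Send each simplex to the layer formed by its two ends. The simplices sent below a layer $(\Gamma,\Gamma')$ form a cone with apex $\Gamma$, by Lemma 2.2-b). Lemma 1.7 and Proposition 2.3 give
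$$K_{n,q}\simeq\mathcal Q_{n,q}\simeq\mathcal X_{n,q}.$$

Going once around $V$ rotates the labels of a diagram by $2q$ places. Call this rotation $R$; it satisfies $R^n=1$. If $(\Gamma_0,\dots,\Gamma_k)$ is realized in a tight structure on $V$, then so is $(\Gamma_0,\dots,\Gamma_k,R\Gamma_0)$: add a parallel copy of the first disc just below it.

Suppose that a component is universally tight and contains an edge $(\Gamma,\Delta)$. In the universal cover we find the tight chain $(\Gamma,\Delta,R^n\Gamma)$, contradicting Lemma 2.2-b). So the component is a single vertex.

Conversely, suppose that a vertex satisfies $R\Gamma=\Gamma$. By Lemma 2.1, the structure is isotopic to one in which all horizontal discs are convex. Its lift to $\mathbf D^2\times\mathbf R$ is then an invariant neighbourhood of a disc, and is tight.

In every other component, therefore, $R\Gamma\ne\Gamma$ for all vertices. Appending $R\Gamma_0$ is then a bijection from the simplices with $\Gamma_k\ne R\Gamma_0$ to the remaining simplices. It raises the dimension by one, so the Euler characteristic vanishes. □

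*Proof of Theorem 1.2.* By Proposition 3.43 and Lemma 1.7, the map $\ell\colon\mathcal S(\Pi)\to\mathcal Q_{n,1}$ is an equivalence. With (1) and Proposition 2.3, this proves the first assertion. The positive and negative regions of $\Gamma(v)$ have Euler characteristics $n-a$ and $n-b$, which gives the Euler number. □

**Corollary 4.1.** *The map $\Xi$ is an equivalence.*

*Proof.* Consider a family of fields indexed by a finite polyhedron. Lemma 1.8-b) gives layers $\lambda_\sigma\in\mathcal Q_{n,1}$, increasing with $\sigma$, such that $\ell(v)\le\lambda_\sigma$ over $\sigma$. By the proof of Lemma 3.3 and compactness, $\ell(\Xi(v))\le\lambda_\sigma$ over $\sigma$ once $u$ is small enough. The maps $\ell$ and $\ell\circ\Xi$ thus send each $\sigma$ into the same contractible set $\mathcal Q_{\le\lambda_\sigma}$. They are therefore homotopic on the family. □

This argument uses only that the contact forms tend to a positive multiple of $\operatorname{Im}(e^{i\theta}\bar v\,dz)$, and that their value on $\partial_\theta$ has the right sign near the zeros.

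### B The thickened torus

*Proof of Theorem 1.3.* We may take the manifold to be $\Sigma\times\mathbf S^1$, where $\Sigma\subset\mathbf C$ is a round annulus centred at $0$. We may take the boundary germs to be $\ker\operatorname{Im}(e^{i\theta}\bar v\,dz)$, with $v=1$ on the inner side and $v=\bar z^{\,m}$ on the outer side. The dividing curves are then level curves of $\varphi+\theta$ and of $(m+1)\varphi+\theta$.

We use the fact that a tight thickened or solid torus contains convex tori of all intermediate slopes [Ho1]. A structure of $\mathcal Y_m$ has no Legendrian curve isotopic to a fibre with zero twisting, since such a curve would lie on a convex torus with vertical dividing set.

Let $\mathcal S(\Sigma)$ be the space of fields $\overline{e^hfg}$ on $\Sigma$ with these boundary germs, where $fg$ has its $m$ roots in $\operatorname{Int}\Sigma$. Given $(f,g)$, the choice of $h$ amounts, up to a convex choice, to a logarithm of $f(0)g(0)$. Identifying $\operatorname{Int}\Sigma$ with $\mathbf C^*$ and rescaling the roots shows that $\mathcal S(\Sigma)$ is equivalent to the space in the theorem.

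Formula (2) associates a contact structure with each $v\in\mathcal S(\Sigma)$ and each suitable $u$. It extends to a tight solid torus, so it has no convex torus of meridional slope. It therefore lies in $\mathcal Y_m$.

For a finite nonempty set $I$ of radial arcs of $\Sigma$, define three spaces:

- $\mathcal S_I\subset\mathcal S(\Sigma)$ is the open set of fields with no zero on these arcs;
- $\mathcal M_I$ is the space of pairs $(v,u)$ with $v\in\mathcal S_I$ and $u=0$ near the arcs and the boundary;
- $\mathcal Y_I\subset\mathcal Y_m$ is the open set of structures for which the annuli over the arcs are convex.

The projection $\mathcal M_I\to\mathcal S_I$ is an equivalence, since $u$ is a convex choice. We claim that $\mathcal M_I\to\mathcal Y_I$ is also one.

Each annulus is divided by two arcs joining its boundary circles, as otherwise it would carry a curve of zero twisting. Their class is given by an integer, which in $\mathcal M_I$ records the winding of $v$ along the radial arc. Fix these integers. As in Lemma 2.1, we may then prescribe in both spaces the germs along the annuli, in the form $\ker\operatorname{Im}(e^{i\theta}\bar v\,dz)$.

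Let $1-n_j$ be the index of $v$ along the boundary of the $j$-th sector. The solid torus over this sector has dividing curves $n_j\varphi+\theta=\mathrm{const}$, where $\varphi$ is now its own angular coordinate. If $n_j=0$, it is overtwisted. If $n_j<0$, the vertical slope is intermediate, which is excluded. So both spaces are empty unless all $n_j\ge1$.

In that case, extend the boundary field of each sector over an outer collar, without zeros, until it satisfies the boundary condition of a $2n_j$-gon. This adds only convex tori, and does not change the homotopy types. By Corollary 4.1 and the remark following it, our part of $\mathcal M_I$ maps by an equivalence to the product of the spaces of tight structures over the sectors. This map factors through the corresponding part of $\mathcal Y_I$, which is a union of components of the product. The claim follows.

A union of open sets is the homotopy colimit of their finite intersections. Hence $\mathcal S(\Sigma)=\bigcup\mathcal S_I\simeq\bigcup\mathcal Y_I$.

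It remains to compare $\bigcup\mathcal Y_I$ with $\mathcal Y_m$. Take a family in $\mathcal Y_m$ indexed by $\mathbf B^d$, with boundary in the union, and fix $d+1$ radial annuli. Near each parameter, a fixed arbitrarily small isotopy makes any one of them convex. Cover $\mathbf B^d$ by $d+1$ collections of pairwise disjoint small closed sets. Over the sets of the $j$-th collection, apply such isotopies near the $j$-th annulus, cut off in the parameter. The whole family moves into the union, and its boundary stays there. So the inclusion is an equivalence. □

### C Legendrian unknots

*Proof of Theorem 1.4.* The group $\mathrm U(2)$ acts simply transitively on the unit vectors of the contact planes of $\mathbf S^3$. So $\mathcal L_{a,b}\cong\mathrm U(2)\times\mathcal L'$, where $\mathcal L'$ is the connected space of embeddings with prescribed initial point and direction.

The inclusion $\mathrm U(2)\subset\mathrm{Cont}(\mathbf S^3)$ is an equivalence [EM, Ha2]. Hence the contactomorphisms fixing this point and direction form a contractible group. This group fibres over $\mathcal L'$, with fibre a subgroup equivalent to the contactomorphism group of the knot exterior $(V,\xi)$; see [FMP]. Thus $\mathcal L'\simeq B\mathrm{Cont}(V,\xi)$.

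Since $\mathrm{Diff}(V)$ is contractible, Gray's theorem identifies this classifying space with the component of $\xi$ in the space of contact structures on $V$. The exterior has integral slope $\mathrm{tb}=-n$, with $n=a+b+1$, and its Euler number is $\pm\mathrm{rot}$. By Theorem 1.2, the component is equivalent to $\mathrm{Rat}_{\min(a,b)}$. □

### D Lens spaces

*Proof of Theorem 1.5.* **a)** Min [Mi, Theorem 1.5] proved that, in every tight lens space, oriented Legendrian cores of Heegaard solid tori are classified up to Legendrian isotopy by their knot type and their rational invariants $\mathrm{tb}$ and $\mathrm{rot}$. Hence every element of $G$ has a representative which is the identity on a standard neighbourhood of a given Legendrian core.

So $G$ is a quotient of the contact mapping class group of the exterior $V$. As $\mathrm{Diff}(V)$ is contractible, that group is the fundamental group of a component of some $\mathcal X_{n,q}$. It is finitely generated by Theorem 1.1.

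**b)** Take $n=p-1$. Then $Y=\mathbf L_{p,1}$ is the union of $V$ and a standard neighbourhood of the Legendrian fibre over $\infty$, glued as in Legendrian surgery. Up to exchanging $a$ and $b$, the structure $\xi_{a,b}$ is therefore given by (2). By a) and Corollary 4.1, the group $G$ is cyclic. It is generated by the class $\delta$ which Gray's theorem associates with a loop of forms (2) along which the resultant winds once.

Consider the loop $f_t=(z-Me^{it})f_1$, with $f_1$ and $g$ fixed and $M$ larger than the moduli of their roots. The resultant winds $b$ times, so this loop gives $\delta^b$.

Formula (2) makes sense for sections of $\mathcal O(p-2)$ which vanish at $\infty$. Take $u$ constant and positive on a neighbourhood of $\{|z|\ge M\}\cup\{\infty\}$, and deform the loop through $(\tau z-Me^{it})f_1g$, with $\tau$ going from $1$ to $0$. At $\tau=0$ the loop is the orbit of one contact structure under rotation of the fibres. It comes from a loop of diffeomorphisms, so $\delta^b=1$.

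Exchanging $f$ and $g$ gives $\delta^a=1$. Hence the order of $\delta$ divides $\gcd(a,b)$. □

## References

[CCMM] F. Cohen, R. Cohen, B. Mann, R. J. Milgram, *The topology of rational functions and divisors of surfaces*, Acta Math. 166 (1991).

[El] Y. Eliashberg, *Filling by holomorphic discs and its applications*, London Math. Soc. Lecture Note Ser. 151 (1990).

[EF] Y. Eliashberg, M. Fraser, *Topologically trivial Legendrian knots*, J. Symplectic Geom. 7 (2009).

[EM] Y. Eliashberg, N. Mishachev, *The space of tight contact structures on $\mathbf R^3$ is contractible*, arXiv:2108.09452.

[FM] E. Fernández, H. Min, *Spaces of Legendrian cables and Seifert fibered links*, arXiv:2310.12385.

[FMP] E. Fernández, J. Martínez-Aguinaga, F. Presas, *Spaces of tight contact structures in dimension 3*, arXiv:2012.14948.

[Gi1] E. Giroux, *Convexité en topologie de contact*, Comment. Math. Helv. 66 (1991).

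[Gi2] E. Giroux, *Structures de contact en dimension trois et bifurcations des feuilletages de surfaces*, Invent. Math. 141 (2000). Numbers refer to the preprint of August 1999.

[GM] E. Giroux, P. Massot, *On the contact mapping class group of Legendrian circle bundles*, Compos. Math. 153 (2017).

[Gr] M. Gromov, *Pseudo holomorphic curves in symplectic manifolds*, Invent. Math. 82 (1985).

[GRW] S. Galatius, O. Randal-Williams, *Homological stability for moduli spaces of high dimensional manifolds. I*, J. Amer. Math. Soc. 31 (2018).

[Ha1] A. Hatcher, *Homeomorphisms of sufficiently large $P^2$-irreducible 3-manifolds*, Topology 15 (1976).

[Ha2] A. Hatcher, *A proof of the Smale conjecture*, Ann. of Math. 117 (1983).

[HKM] K. Honda, W. Kazez, G. Matić, *Pinwheels and bypasses*, Algebr. Geom. Topol. 5 (2005).

[Ho1] K. Honda, *On the classification of tight contact structures I*, Geom. Topol. 4 (2000).

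[Ho2] K. Honda, *Gluing tight contact structures*, Duke Math. J. 115 (2002).

[HT] K. Honda, Y. Tian, *Contact categories of disks*, arXiv:1608.08325.

[Ma] D. Mathews, *Chord diagrams, contact-topological quantum field theory, and contact categories*, arXiv:0903.1453.

[Mc] M. McCord, *Singular homology groups and homotopy groups of finite topological spaces*, Duke Math. J. 33 (1966).

[Mi] H. Min, *The contact mapping class group and rational unknots in lens spaces*, arXiv:2207.03590.

[Se] G. Segal, *The topology of spaces of rational functions*, Acta Math. 143 (1979).

[We] M. Weiss, *What does the classifying space of a category classify?*, Homology Homotopy Appl. 7 (2005).
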